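\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,esint,hyperref}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\inj}{\operatorname{inj}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\Vol}{\operatorname{Vol}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]

\begin{document}

\title{A Short Proof of the Energy Identity for Stationary Yang Mills}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $A_i$ be Yang-Mills connections of bounded energy over a Riemannian $n$-manifold, with defect measure $\nu=e(x)\,d\cH^{n-4}$. Naber and Valtorta proved that $e(x)$ is almost everywhere a finite sum of bubble energies, and that the hessian of the curvature satisfies an a priori $L^1$ bound. We give short proofs of both theorems in the same generality. The refined Kato inequality bounds $(1+|F_A|^2)^{1/4}$ in $W^{1,2}$ by the energy, with no smallness assumption, and each theorem follows from this bound and a Hardy inequality. For the energy identity we use the classical Hardy inequality on one four dimensional slice. For the hessian estimate we prove a Hardy inequality weighted by the regularity scale, and the resulting bound is quadratic in the energy. No annular regions, harmonic gauges or inductive coverings are needed.
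\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $P\to M$ be a principal bundle with compact structure group $G\subseteq \mathrm{SO}(k)$ over a smooth Riemannian manifold $(M^n,g)$, $n\ge 4$. As in \cite{NV}, a stationary Yang-Mills connection will mean a smooth critical point of the energy $\int|F_A|^2$.

A sequence $A_i$ of such connections with bounded energy has a subsequence which converges modulo gauge, away from a closed set of codimension four, to a connection $A$ \cite{UhLp,Nak}. Energy may be lost in the limit, and Tian \cite{Tian} showed that the loss takes the form
\begin{align}\label{e:defect}
|F_{A_i}|^2dv_g\to |F_A|^2dv_g+\nu\, ,\qquad \nu=e(x)\,\cH^{n-4}\big|_S\, ,
\end{align}
with $S=\supp\nu$ an $(n-4)$-rectifiable set. The energy identity computes the density $e(x)$ from the blow ups of the sequence at $x$. By the blow up of a connection at $(x,r)$ we mean the same connection viewed on $(M,r^{-2}g,x)$.

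\begin{definition}\label{d:bubble}
We use the following terminology.
\begin{enumerate}
\item A \emph{bubble} $B$ is the pullback to $\R^n=\cL\times\cL^\perp$, where $\dim\cL=n-4$, of a smooth Yang-Mills connection on $\cL^\perp$ whose energy $E[B]\equiv\int_{\cL^\perp}|F_B|^2$ is finite.
\item We write $B\in\cB[x]$ if, along a subsequence, there are $x_i\to x$ and $r_i\to0$ such that the blow ups of $A_i$ at $(x_i,r_i)$ converge to $B$. The convergence is smooth modulo gauge away from finitely many translates of $\cL$.
\item Two bubbles, arising from $(x_i,r_i)$ and $(x_i',r_i')$ along the same subsequence, are \emph{distinct} if
\begin{align}\label{e:distinct}
\frac{r_i}{r_i'}+\frac{r_i'}{r_i}+\frac{d(x_i,x_i')}{r_i+r_i'}\to\infty\, .
\end{align}
\end{enumerate}
\end{definition}

The exceptional planes in (2) allow for bubbles which form on top of other bubbles. By conformal invariance and \cite{UhRem}, every bubble may be regarded as a Yang-Mills connection on $S^4$.

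That $e(x)$ is a sum of bubble energies was shown for generalized instantons by Tian \cite{Tian}. Rivi\`ere \cite{Riv} proved it for all Yang-Mills connections when $n=4$, and for $n>4$ under the hypothesis that $\nabla^2F_{A_i}$ is bounded in $L^1$. Naber and Valtorta \cite{NV} then established both the identity and the hessian bound unconditionally. Their proof decomposes a ball into bubble regions and annular regions, builds harmonic $\epsilon$-gauges on the annular regions, and controls these gauges by a superconvexity estimate. Annular decompositions also underlie the later proofs of the corresponding results for harmonic maps \cite{NVhm,DWW,Li}.

The purpose of this paper is to prove the two main theorems of \cite{NV} without any such decomposition. We use no result from \cite{NV} or \cite{Riv}.

\subsection{Main Result for a Fixed Connection}

We work over a ball $B_2=B_2(p)\subseteq M$ with compact closure, and assume
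\begin{align}\label{e:assumptions}
|\sec|<K^2\ \text{ on }B_2\, ,\qquad \inj(p)>K^{-1}\, .
\end{align}

\begin{theorem}[$L^1$ Hessian Estimate]\label{t:hessian}
If \eqref{e:assumptions} holds and $A$ is a stationary Yang-Mills connection with $\fint_{B_2}|F_A|^2\le\Lambda$, then
\begin{align}
\fint_{B_1}|\nabla^2F_A|\le C(n,k,K)\,(1+\Lambda)^2\, .
\end{align}
\end{theorem}

\begin{remark}
The bound in \cite{NV} is a constant $C(n,k,K,\Lambda)$ whose dependence on $\Lambda$ is not explicit.
\end{remark}

\subsection{Main Result for Weak Limits}

\begin{theorem}[Energy Identity]\label{t:identity}
Assume \eqref{e:assumptions}, and let $A_i\to A$ be stationary Yang-Mills connections with $\fint_{B_2}|F_{A_i}|^2\le\Lambda$ and defect measure $\nu$ as in \eqref{e:defect}. Then for $\cH^{n-4}$-a.e.\ $x\in\supp\nu$ there are finitely many pairwise distinct bubbles $B^1,\ldots,B^N\in\cB[x]$ with
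\begin{align}
e(x)=\sum_{j=1}^N E[B^j]\, .
\end{align}
\end{theorem}

\subsection{Outline of the Proofs and Their Sources}

Both theorems rest on one estimate for the scalar function $v=(1+|F|^2)^{1/4}$. The Bochner formula and the refined Kato inequality give
\begin{align}\label{e:outline:bochner}
\tfrac{4}{n-2}\,|\nabla v|^2\le\Delta (v^2)+Cv^4\, .
\end{align}
The nonlinear term $v^4=1+|F|^2$ is essentially the energy density, so it does not have to be absorbed. We simply integrate it, and find that $v$ is bounded in $W^{1,2}$ however large the energy is. Since $\int|\nabla|F|^{1/2}|^2$ scales like the energy, this bound is strong enough to control the regions between bubbles.

For the energy identity we restrict to a well chosen four dimensional slice transverse to $S$. After all bubbles have been extracted, $d^2|F|$ is uniformly small on the rest of the slice, where $d$ is the distance to a bounded number of points. Hardy's inequality then gives
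\begin{align}\label{e:outline:neck}
\int_{\text{rest}}|F|^2\le\sup_{\text{rest}}\big(d^2|F|\big)\int_{\text{slice}}\frac{v^2}{d^2}\le o(1)\,\|v\|^2_{W^{1,2}(\text{slice})}\to0\, .
\end{align}
This is carried out in Sections \ref{s:slices} and \ref{s:identity}.

For the hessian estimate let $r_A$ be the regularity scale. Linear elliptic estimates bound $\int|\nabla^2F|$ by $\int v^2r_A^{-2}$, so what we need is a Hardy inequality with weight $r_A^{-2}$. It holds because the potential
\begin{align}
h(x)=\int d(x,y)^{3-n}\,v^4(y)\,dy
\end{align}
satisfies $h\le C(1+\Lambda)r_A^{-1}$ by monotonicity, and $-\Delta h\ge c\,r_A^{-3}$ by $\epsilon$-regularity. This occupies Sections \ref{s:hardy} and \ref{s:hessian}, which are independent of Sections \ref{s:slices} and \ref{s:identity}.

The ingredients come from the following sources. The refined Kato inequality for Yang-Mills fields is due to R\aa de \cite{Rade} for $n=4$. In higher dimensions it is due to Smith and Uhlenbeck \cite{SU}, and with the constant used here to Cibotaru and Vieira \cite{CV}; see \cite{CGH} for the general theory. Smith and Uhlenbeck use an inequality of the form \eqref{e:outline:bochner} to remove singularities at small energy, and we claim no novelty for that inequality or for its integration.

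The slicing method is that of \cite{Lin,Tian,LR,Riv}, and \eqref{e:outline:neck} is an elementary version of the $L^{2,1}$--$L^{2,\infty}$ duality in \cite{LR,Riv}. Extracting bubbles until a weighted supremum is small is a standard device for critical equations, see \cite{DHR}. Our Hardy inequality is of Fefferman--Phong type \cite{Fef,Shen}, and is proved by the classical method of positive supersolutions. The contribution of this paper is to show that the $W^{1,2}$ bound on $v$ can take the place of Rivi\`ere's hypothesis, and that it also implies that hypothesis.

\section{Preliminaries}\label{s:prelim}

Unless other dependences are indicated, $C$ and $c$ are positive constants depending only on $n$ and $k$. We write $F=F_A$ and $F[X]=F(X,\cdot)$, and set $\Delta=-\nabla^*\nabla$. In an orthonormal frame $\{X_a\}$ our convention is $|F|^2=\sum_{a<b}|F_{ab}|^2$, so that $\sum_a|F[X_a]|^2=2|F|^2$.

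We call $B_{10}=B_{10}(p)$ a \emph{normalized ball} if it has compact closure and
\begin{align}\label{e:normalized}
|\sec|\le(10n)^{-2}\, ,\qquad \inj\ge10\qquad\text{on }B_{10}\, .
\end{align}
Balls $B_r(x)\subseteq B_{10}$ are then uniformly bilipschitz to Euclidean balls. In the next two subsections $A$ is a Yang-Mills connection over a normalized ball.

\subsection{The Yang Mills Equations and Monotonicity}

The curvature solves $d_AF=d_A^*F=0$. The Weitzenb\"ock formula \cite{BL} therefore gives
\begin{align}\label{e:weitzenbock}
|\Delta F|\le C(1+|F|)\,|F|\, .
\end{align}
The equations also imply the stationary equation
\begin{align}\label{e:stationary}
\operatorname{div}\big(|F|^2g-2\langle F[\cdot],F[\cdot]\rangle\big)=0\, .
\end{align}
Let $\theta_r(x)=r^{4-n}\int_{B_r(x)}|F|^2$. The monotonicity formula \cite{Price,Tian}, which follows from \eqref{e:stationary} and hessian comparison, yields
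\begin{align}\label{e:monotonicity}
\theta_s(x)\le C\,\theta_r(x)\qquad\text{if }s\le r\text{ and }B_r(x)\subseteq B_{10}\, .
\end{align}

\subsection{\texorpdfstring{$\epsilon$}{epsilon}-Regularity and the Regularity Scale}

\begin{theorem}[\cite{UhRem,Nak}, see also \cite{Tian}]\label{t:eps}
There is $\epsilon_0(n,k)>0$ such that if $B_r(x)\subseteq B_{10}$ and $\theta_r(x)\le\epsilon_0$, then $r^4\sup_{B_{r/2}(x)}|F|^2\le\epsilon_0^{-1}\theta_r(x)$.
\end{theorem}

A bubble satisfies $\theta_r(x)\le CE[B]$ for all $x$ and $r$. Letting $r\to\infty$ in Theorem \ref{t:eps} we see that
\begin{align}\label{e:gap}
E[B]\ge c\qquad\text{for every nonflat bubble }B\, .
\end{align}

\begin{definition}\label{d:scale}
For $\delta>0$ and $x\in B_9$ the \emph{regularity scale} is
\begin{align}
r^\delta_A(x)=\max\big\{0<r\le1:\ r^2|F|\le\delta\text{ on }B_r(x)\big\}\, ,\qquad r_A\equiv r_A^1\, .
\end{align}
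\end{definition}

The function $r_A^\delta$ is positive and $1$-Lipschitz. If $r=r_A^\delta(x)<1$, then the maximum of $r^2|F|$ on $\overline B_r(x)$ equals $\delta$.

\subsection{Compactness and Defect Measures}

\begin{theorem}[\cite{UhLp,UhRem}]\label{t:uhlenbeck}
The following hold:
\begin{enumerate}
\item Let $A_i$ be Yang-Mills connections for a smoothly converging sequence of metrics on an open set. If the curvatures are locally uniformly bounded, then a subsequence converges in $C^\infty_{loc}$ modulo gauge to a Yang-Mills connection.
\item A finite energy Yang-Mills connection over a punctured ball in $\R^4$ extends, after a change of gauge, smoothly across the puncture.
\end{enumerate}
\end{theorem}

\begin{theorem}[\cite{Tian}]\label{t:tian}
In \eqref{e:defect} the set $S$ is $(n-4)$-rectifiable with locally finite $\cH^{n-4}$ measure, and $0<e(x)<\infty$ for $\cH^{n-4}$-a.e.\ $x\in S$.
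\end{theorem}

A rectifiable measure has a tangent plane almost everywhere. Moreover, the $(n-4)$-density of the $L^1$ function $|F_A|^2$ vanishes $\cH^{n-4}$-almost everywhere. Let $\Phi_\lambda(\xi)=\exp_x(\lambda\xi)$. It follows that for $\cH^{n-4}$-a.e.\ $x\in S$ there is an $(n-4)$-plane $\cL\subseteq T_xM$ with
\begin{align}\label{e:tangent}
\lambda^{4-n}(\Phi_\lambda^{-1})_*\big(|F_A|^2dv_g+\nu\big)\to e(x)\,\cH^{n-4}\big|_\cL\qquad\text{as }\lambda\to0\, .
\end{align}
This is all that we will use about $\nu$.

\section{The Square Root of the Curvature}\label{s:root}

This section contains the estimate shared by the two main proofs.

\begin{theorem}[Square Root Estimate]\label{t:root}
Let $A$ be a Yang-Mills connection over a normalized ball, and let $v=(1+|F|^2)^{1/4}$. Then
\begin{align}
\int_{B_3}\big(v^2+|\nabla v|^2\big)\le C\int_{B_4}\big(1+|F|^2\big)\, .
\end{align}
\end{theorem}

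It depends on the refined Kato inequality, which we state in the following form.

\begin{lemma}[\cite{SU,CV}]\label{l:kato}
In any orthonormal frame, $|\nabla_1F|^2\le(n-2)\sum_{a>1}|\nabla_aF|^2$.
\end{lemma}

\begin{proof}
For $a,b>1$ the Yang-Mills equation and the Bianchi identity read
\begin{align}
\nabla_1F_{1b}=-\sum_{a>1,\,a\ne b}\nabla_aF_{ab}\, ,\qquad \nabla_1F_{ab}=\nabla_aF_{1b}-\nabla_bF_{1a}\, .
\end{align}
By Cauchy--Schwarz and $n\ge4$,
\[
|\nabla_1F|^2\le\sum_{a,b>1,\ a\neq b}\Big((n-2)|\nabla_aF_{ab}|^2+2|\nabla_aF_{1b}|^2\Big)\le(n-2)\sum_{a>1}|\nabla_aF|^2\, .\qedhere
\]
\end{proof}

\subsection{Proof of Theorem \ref{t:root}}

Let $u=v^2=(1+|F|^2)^{1/2}$. At a given point choose the frame so that $\nabla u$ is a multiple of the first vector. Since $u\nabla_1u=\langle F,\nabla_1F\rangle$, we have $|\nabla u|\le|\nabla_1F|$. Lemma \ref{l:kato} and \eqref{e:weitzenbock} give
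\begin{align}
u\Delta u&=|\nabla F|^2-|\nabla u|^2+\langle F,\Delta F\rangle\notag\\
&\ge\sum_{a>1}|\nabla_aF|^2-Cu^3\ge\frac{|\nabla u|^2}{n-2}-Cu^3\, .
\end{align}
Dividing by $u$ we obtain \eqref{e:outline:bochner}. Let $\phi$ be a cutoff function supported in $B_4$, with $\phi=1$ on $B_3$ and $|\nabla\phi|\le2$. Multiplying \eqref{e:outline:bochner} by $\phi^2$ and integrating by parts,
\begin{align}
\frac4{n-2}\int\phi^2|\nabla v|^2\le4\int\phi\, v\,|\nabla\phi|\,|\nabla v|+C\int\phi^2v^4\, .
\end{align}
By Young's inequality $\int\phi^2|\nabla v|^2\le C\int\big(v^2|\nabla\phi|^2+\phi^2v^4\big)$. The theorem follows because $v^2\le v^4=1+|F|^2$. \qed

\section{Good Slices}\label{s:slices}

In this section we reduce the energy identity to a question on a single four dimensional disk. Let $m=n-4$. We write points of $\R^n=\cL\times\R^4$ as $\xi=(z,y)$, where $\cL=\R^m$ carries the first $m$ coordinates. Let $D$ be the unit ball of $\R^4$, and set $|F[\cL]|^2=\sum_{a\le m}|F[\partial_a]|^2$.

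\begin{definition}\label{d:concentrate}
Let $A_i$ be Yang-Mills connections, with curvatures $F_i$, over balls which exhaust $\R^n$, for metrics $g_i$ converging in $C^\infty_{loc}$ to the Euclidean metric $g_0$. We say that $A_i$ \emph{concentrates on $\cL$ with density $e$} if $|F_i|^2dv_{g_i}\to e\,\cH^m|_\cL$ as Radon measures.
\end{definition}

We fix such a sequence, and for it we use Euclidean norms, balls and integrals. On compact sets these differ from those of $g_i$ by factors tending to one. Hence \eqref{e:monotonicity} and Theorem \ref{t:eps} remain valid for large $i$ after a change of constants. In particular,
\begin{align}\label{e:off_plane}
F_i\to0\quad\text{locally uniformly on }\R^n\setminus\cL\, .
\end{align}

Our first result selects the slice. Conditions (s1) and (s2) are the usual ones from \cite{Lin,Tian}, and (s3) is where Theorem \ref{t:root} enters.

\begin{theorem}[Existence of Good Slices]\label{t:slices}
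There are $z_i\in\cL$ with $|z_i|\le1$ such that
\begin{enumerate}
\item[(s1)] $\displaystyle\int_D|F_i|^2(z_i,y)\,dy\to e$,
\item[(s2)] $\displaystyle\sup_{0<r\le1}\ r^{-m}\int_{\{|z-z_i|<r\}\times D}|F_i[\cL]|^2\to0$,
\item[(s3)] $\displaystyle\limsup_{i\to\infty}\ \sup_{q\in\R^4}\int_D\frac{|F_i|(z_i,y)}{|y-q|^2}\,dy<\infty$.
\end{enumerate}
\end{theorem}

Our second result says that every blow up centered on a good slice subconverges to a bubble. Given $y_i\in\R^4$ and $r_i>0$, the blow up at $(y_i,r_i)$ will mean the pullback $A_i'$ of $A_i$ by $\xi\mapsto(z_i,y_i)+r_i\xi$. We denote its curvature by $F_i'$.

\begin{theorem}[Blow Ups on Good Slices]\label{t:blowup}
Let $y_i\to0$ and $r_i\to0$. After passing to a subsequence, there are a possibly flat bubble $B$, invariant under $\cL$, and a finite set $Z\subseteq\R^4$ such that
\begin{enumerate}
\item $A_i'\to B$ in $C^\infty_{loc}$ modulo gauge on $\cL\times(\R^4\setminus Z)$.
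\item If the $F_i'$ are uniformly bounded on a neighborhood of $(0,w)$ in $\R^n$, then $w\notin Z$.
\end{enumerate}
\end{theorem}

Both proofs use the stationary equation \eqref{e:stationary}, which in coordinates reads
\begin{align}\label{e:coordinates}
\partial_a|F_i|^2=\sum_b\partial_b\Big(2\langle F_i[\partial_a],F_i[\partial_b]\rangle+\cR_i^{ab}\Big)+\cR_i^a\, .
\end{align}
The terms $\cR_i^{ab}$ and $\cR_i^a$ are bounded by $C(|g_i-g_0|+|\partial g_i|)|F_i|^2$, and so tend to zero in $L^1_{loc}$.

\subsection{A Constancy Lemma}

The following is a form of Allard's strong constancy lemma \cite{All}. The proof by a weak type estimate follows an idea from \cite{DR}.

\begin{lemma}\label{l:constancy}
Let $f_i,P_i^{ab},Q_i^a\in C_c^\infty(\R^m)$ satisfy $\partial_af_i=\sum_b\partial_bP_i^{ab}+Q_i^a$. Assume that $f_i$ and $Q_i^a$ are bounded in $L^1$, that $P_i^{ab}\to0$ in $L^1$, and that $f_i\to f\in L^1$ as distributions. Then $f_i\to f$ locally in measure.
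\end{lemma}

\begin{proof}
Taking the divergence of the equation gives
\begin{align}
f_i=(1-\Delta)^{-1}\Big(f_i-\sum_a\partial_aQ^a_i\Big)-\sum_{a,b}(1-\Delta)^{-1}\partial_a\partial_bP_i^{ab}\, .
\end{align}
The operators $(1-\Delta)^{-1}\partial_a\partial_b$ are of weak type $(1,1)$ by Calder\'on--Zygmund theory \cite{Stein}. The last sum therefore tends to zero in measure, as well as in distributions. The operators $(1-\Delta)^{-1}$ and $(1-\Delta)^{-1}\partial_a$ are convolutions with $L^1$ functions, so the first term is precompact in $L^1_{loc}$. It converges to $f$ in distributions, and hence in $L^1_{loc}$.
\end{proof}

\subsection{Proof of Theorem \ref{t:slices}}

Let $U$ be the unit ball of $\cL$. If $n=4$ then $U$ is a point, and the next two claims are immediate.

\medskip\noindent{\bf Claim 1:} $F_i[\cL]\to0$ in $L^2_{loc}$.\medskip

Let $\phi\in C_c^\infty(\R^n)$ be nonnegative. We test \eqref{e:coordinates} with $\phi\,\xi_a$ and sum over the four indices $a>m$. Since $4|F_i|^2-2\sum_{a>m}|F_i[\partial_a]|^2=2|F_i[\cL]|^2$, this gives
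\begin{align}
2\int\phi\,|F_i[\cL]|^2\le C\int|y|\,|\nabla\phi|\,|F_i|^2+o(1)\, .
\end{align}
The right side tends to zero because the limit measure is supported in $\{y=0\}$.

\medskip\noindent{\bf Claim 2:} The functions $z\mapsto\int_D|F_i|^2(z,y)\,dy$ converge to $e$ in measure on $U$.\medskip

Choose $\eta\in C_c^\infty(\cL)$ equal to one on $U$ and $\chi\in C_c^\infty(\R^4)$ equal to one on $D$. For $a,b\le m$ let
\begin{align}
f_i=\eta\int\chi\,|F_i|^2\,dy\, ,\qquad P_i^{ab}=\eta\int\chi\,\Big(2\langle F_i[\partial_a],F_i[\partial_b]\rangle+\cR_i^{ab}\Big)\,dy\, .
\end{align}
Then $f_i\to e\eta$ as distributions, and $P_i^{ab}\to0$ in $L^1$ by Claim 1. Multiplying \eqref{e:coordinates} by $\eta\chi$ and integrating in $y$ gives $\partial_af_i=\sum_{b\le m}\partial_bP_i^{ab}+Q_i^a$. Here $Q^a_i$ collects the contribution of $\cR_i^a$ and the terms in which a derivative falls on $\eta$ or $\chi$. Both $f_i$ and $Q_i^a$ are bounded in $L^1$ by the local energy bound. Lemma \ref{l:constancy} shows that $f_i\to e$ in measure on $U$, and \eqref{e:off_plane} lets us replace $\chi$ by the indicator function of $D$. This proves the claim.

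\medskip

By Claim 1 and the weak type $(1,1)$ bound for the maximal function on $\cL$, the supremum in (s2), viewed as a function of the center, also tends to zero in measure on $U$. Thus there are sets $U_i\subseteq U$ with $\cH^m(U\setminus U_i)\to0$ such that (s1) and (s2) hold for every choice of $z_i\in U_i$.

Now let $v_i=(1+|F_i|_{g_i}^2)^{1/4}$. By Theorem \ref{t:root} the $v_i$ are bounded in $W^{1,2}(U\times D)$. By Fubini's theorem and Chebyshev's inequality, for large $i$ we can pick $z_i\in U_i$ so that $v_i(z_i,\cdot)$ is bounded in $W^{1,2}(D)$. Hardy's inequality $\int_{\R^4}|y-q|^{-2}f^2\le\int_{\R^4}|\nabla f|^2$ and the Sobolev extension theorem give
\begin{align}
\int_D\frac{v_i^2(z_i,y)}{|y-q|^2}\,dy\le C\,\|v_i(z_i,\cdot)\|^2_{W^{1,2}(D)}\qquad\text{for all }q\in\R^4\, .
\end{align}
Since $|F_i|\le2v_i^2$ for large $i$, this proves (s3). \qed

\subsection{Proof of Theorem \ref{t:blowup}}

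The $A_i'$ are Yang-Mills for metrics which again converge smoothly to $g_0$. For every $R>0$ we have by \eqref{e:monotonicity} and (s2) that
\begin{align}\label{e:blowup}
\limsup_{i\to\infty}\int_{B_R}|F_i'|^2\le Ce\,R^m\, ,\qquad\int_{B_R}|F_i'[\cL]|^2\to0\, .
\end{align}
Pass to a subsequence with $|F_i'|^2d\xi\to\mu$. By \eqref{e:coordinates} for $A_i'$ and Cauchy--Schwarz, $\partial_a\mu=0$ for $a\le m$. Thus $\mu=dz\otimes\sigma$ for a measure $\sigma$ on $\R^4$, which is finite by \eqref{e:blowup}.

Let $\omega_m$ be the volume of the unit ball of $\cL$, and let $Z$ be the finite set of points $w$ with $\omega_m\sigma(\{w\})\ge\epsilon_0$. Under the hypothesis of (2) the measure $\mu$ is absolutely continuous near $(0,w)$, so $\sigma(\{w\})=0$. This proves (2).

If $w\notin Z$, then $r^{-m}\mu(\overline B_r(z,w))<\epsilon_0$ for all $z$ and all small $r$. By Theorems \ref{t:eps} and \ref{t:uhlenbeck}, a subsequence converges on $\cL\times(\R^4\setminus Z)$ to a Yang-Mills connection $B$, and $F_B[\cL]=0$ by \eqref{e:blowup}. Parallel transport in the directions of $\cL$ then identifies $B$ with the pullback of its restriction to $\{0\}\times(\R^4\setminus Z)$. That restriction is Yang-Mills with energy at most $\sigma(\R^4)$, so it extends across $Z$ by Theorem \ref{t:uhlenbeck}. Hence $B$ is a bubble. \qed

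\section{Proof of the Energy Identity}\label{s:identity}

We now prove Theorem \ref{t:identity} at every point $x$ where \eqref{e:tangent} holds. If $\lambda_i\to0$ slowly enough, then by \eqref{e:defect} and \eqref{e:tangent} the connections $\Phi_{\lambda_i}^*A_i$, with the metrics $g_i=\lambda_i^{-2}\Phi_{\lambda_i}^*g$, concentrate on $\cL$ with density $e=e(x)$. We rename these connections $A_i$ and choose good slices $z_i$ by Theorem \ref{t:slices}. We abbreviate $|F_i|(y)=|F_i|(z_i,y)$.

A blow up at $(y_i,r_i)$ as in Theorem \ref{t:blowup} is a blow up of the original sequence at the points $\Phi_{\lambda_i}(z_i,y_i)\to x$ and the scales $\lambda_ir_i\to0$. Its limit thus lies in $\cB[x]$, and condition \eqref{e:distinct} may be checked on the pairs $(y_i,r_i)$. By (s1), it remains to show that such limits account for all the energy on the slice.

\subsection{A Maximal Family of Bubbles}

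Suppose that along some subsequence we have $N\ge0$ pairwise distinct nonflat bubbles $B^j$, obtained from Theorem \ref{t:blowup} at $(y_i^j,r_i^j)$, with exceptional sets $Z^j$. After passing to a further subsequence, each sequence $(y_i^l-y_i^j)/r_i^j$ converges in $\R^4\cup\{\infty\}$. We add the finite limits to $Z^j$. For $R>1$ define
\begin{align}
W^j(R)=\big\{w\in\R^4:\ |w|\le R,\ \dist(w,Z^j)\ge R^{-1}\big\}\, ,\qquad\Omega_i^j(R)=y_i^j+r_i^j\,W^j(R)\, .
\end{align}

For fixed $R$ and large $i$ the sets $\Omega_i^j(R)$ lie in $D$ and are pairwise disjoint. Indeed, suppose that $l\neq j$ and that $\Omega_i^l(R)$ meets $\Omega_i^j(R)$ along a subsequence, on which we may assume $r_i^l\le r_i^j$. Then $|y_i^l-y_i^j|\le2Rr_i^j$, so \eqref{e:distinct} forces $r_i^l/r_i^j\to0$. The sets $(\Omega_i^l(R)-y_i^j)/r_i^j$ therefore shrink to a point of $Z^j$, and eventually miss $W^j(R)$. This is a contradiction.

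By smooth convergence and the scale invariance of the energy in dimension four, $\int_{\Omega_i^j(R)}|F_i|^2dy\to\int_{W^j(R)}|F_{B^j}|^2$. If $R_i\to\infty$ slowly enough, then $\Omega_i\equiv\bigcup_j\Omega_i^j(R_i)\subseteq D$ satisfies
\begin{align}\label{e:bubble_energy}
\int_{\Omega_i}|F_i|^2\,dy\to\sum_{j=1}^NE[B^j]\, .
\end{align}
Together with (s1) and \eqref{e:gap} this shows that $N\le Ce$. We may therefore fix a subsequence and a family for which $N$ is as large as possible.

\subsection{Vanishing of the Remaining Energy}

Define
\begin{align}
Y_i=\{0\}\cup\bigcup_j\big(y_i^j+r_i^jZ^j\big)\, ,\qquad d_i(y)=\dist(y,Y_i)\, .
\end{align}
The cardinality of $Y_i$ is bounded independently of $i$. Also $y_i^j\in Y_i$, because $0\in Z^j$.

\medskip\noindent{\bf Claim:} $\sup_{D\setminus\Omega_i}d_i^2\,|F_i|\to0$.\medskip

If not, then along a subsequence there are $\delta>0$ and $w_i\in D\setminus\Omega_i$ with $d_i(w_i)^2|F_i|(w_i)\ge16\delta$. We will use these points to find one more bubble. Since $d_i(w_i)\le|w_i|\le 1$, we have $w_i\to0$ by \eqref{e:off_plane}.

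Let $\rho_i(y)=r^\delta_{A_i}(z_i,y)$ be the regularity scale of Definition \ref{d:scale}, computed with $n$-dimensional Euclidean balls. Then $\rho_i(w_i)\le d_i(w_i)/4$. Let $y_i$ minimize $\rho_i(y)+\frac12|y-w_i|$ over $\overline D$, and set $r_i=\rho_i(y_i)$. Comparing with $y=w_i$ gives
\begin{align}\label{e:picking}
r_i+\tfrac12|y_i-w_i|\le\tfrac14d_i(w_i)\, ,
\end{align}
so $y_i\to0$ and $r_i\to0$. Let $B$ and $Z$ be given by Theorem \ref{t:blowup} for the blow ups at $(y_i,r_i)$.

For large $i$ and $|y-y_i|\le r_i$, minimality gives $\rho_i(y)\ge r_i-\frac12|y-y_i|\ge r_i/2$. After rescaling, this says that $|F_i'|\le4\delta$ on $B_{1/2}(0,w)$ for every $w\in\overline D$. Hence $Z\cap\overline D=\emptyset$, and the convergence is smooth on $\overline B_1\subseteq\R^n$. By the definition of $r_i$ we have $\max_{\overline B_1}|F_i'|=\delta$. Thus $B$ is nonflat.

Since $N$ is maximal, $B$ fails to be distinct from some $B^j$. Along a subsequence there is then a constant $T$ with $r_i^j\le Tr_i$ and $|y_i-y_i^j|\le Tr_i^j$. Using \eqref{e:picking} and $d_i(w_i)\le|w_i-y_i^j|$ we obtain
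\begin{align}
d_i(w_i)\ge4r_i\ge T^{-1}r_i^j\, ,\qquad|w_i-y_i^j|\le\tfrac12|w_i-y_i^j|+Tr_i^j\, .
\end{align}
Therefore $w_i\in\Omega_i^j(2T)\subseteq\Omega_i$ for large $i$. This contradiction proves the Claim.

\medskip

Since $d_i^{-2}\le\sum_{q\in Y_i}|y-q|^{-2}$, the Claim and (s3) give
\begin{align}
\int_{D\setminus\Omega_i}|F_i|^2\,dy\le\Big(\sup_{D\setminus\Omega_i}d_i^2\,|F_i|\Big)\sum_{q\in Y_i}\int_D\frac{|F_i|(y)}{|y-q|^2}\,dy\to0\, .
\end{align}
Combining this with (s1) and \eqref{e:bubble_energy} we conclude that $e(x)=\sum_jE[B^j]$, which proves Theorem \ref{t:identity}. \qed

\section{A Hardy Inequality for the Regularity Scale}\label{s:hardy}

We return to a single Yang-Mills connection $A$ over a normalized ball, and set
\begin{align}
\Lambda_0=1+\int_{B_{10}}|F|^2\, .
\end{align}
The result of this section is that $r_A$ obeys the same kind of Hardy inequality as the distance to a plane of codimension four.

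\begin{theorem}[Hardy Inequality]\label{t:hardy}
Every Lipschitz function $f$ with compact support in $B_3$ satisfies
\begin{align}
\int r_A^{-2}f^2\le C\Lambda_0\int|\nabla f|^2\, .
\end{align}
\end{theorem}

We prove it by exhibiting a positive supersolution.

\begin{lemma}\label{l:potential}
Let $\mu=(1+|F|^2)\,dv_g\big|_{B_5}$ and $h(x)=\int d(x,y)^{3-n}\,d\mu(y)$. Then $h\in C^2(B_3)$, and on $B_3$ we have
\begin{align}
0<h\le C\Lambda_0\,r_A^{-1}\, ,\qquad-\Delta h\ge c\,r_A^{-3}\, .
\end{align}
\end{lemma}

\subsection{Proof of Lemma \ref{l:potential}}

Fix $x\in B_3$ and let $r=r_A(x)$. We first observe that
\begin{align}\label{e:mass}
\mu(B_s(x))\le C\Lambda_0\,s^{n-4}\ \text{ for all }s>0\, ,\qquad\mu(B_{2r}(x))\ge c\,r^{n-4}\, .
\end{align}
The upper bound follows from \eqref{e:monotonicity} for $s\le1$ and is trivial for $s\ge1$. If $r=1$, the lower bound comes from the volume term in $\mu$. If $r<1$, there is $y\in\overline B_r(x)$ with $r^2|F|(y)=1$, and then $\theta_r(y)\ge\epsilon_0$ by Theorem \ref{t:eps}.

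The density of $\mu$ is at most $2r^{-4}$ on $B_r(x)$. Splitting the complement of this ball into dyadic annuli, we get from \eqref{e:mass} that
\begin{align}
h(x)\le Cr^{-4}\cdot r^3+\sum_{j\ge0}(2^jr)^{3-n}\mu\big(B_{2^{j+1}r}(x)\big)\le C\Lambda_0\,r^{-1}\, .
\end{align}

Next let $y\in B_5$ and $d=d(\cdot,y)$. On $B_3$ we have $d<8$, and the minimizing geodesics to $y$ stay in $B_8$. By \eqref{e:normalized} and hessian comparison, $d$ is smooth on $B_3\setminus\{y\}$ with $|\nabla^2d|\le C/d$ and
\begin{align}
d\,\Delta d\ge(n-1)\,\tfrac{d}{10n}\cot\tfrac{d}{10n}\ge n-\tfrac32\, .
\end{align}
Consequently
\begin{align}
-\Delta d^{3-n}=(n-3)\big(d\,\Delta d-(n-2)\big)\,d^{1-n}\ge\tfrac12d^{1-n}\, .
\end{align}
The kernel $d^{3-n}$ and its first two derivatives are $O(d^{1-n})$, which is integrable, and $\mu$ has bounded density. So $h$ is $C^2$ and may be differentiated twice under the integral. By \eqref{e:mass},
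\begin{align}
-\Delta h(x)\ge\tfrac12(2r)^{1-n}\mu(B_{2r}(x))\ge c\,r^{-3}\, ,
\end{align}
as claimed. \qed

\subsection{Proof of Theorem \ref{t:hardy}}

By Lemma \ref{l:potential} we have $r_A^{-2}\le C\Lambda_0(-\Delta h)/h$ on $B_3$. An integration by parts gives
\begin{align}
\int\frac{-\Delta h}{h}\,f^2=\int\Big(2\frac fh\langle\nabla h,\nabla f\rangle-\frac{f^2}{h^2}|\nabla h|^2\Big)\le\int|\nabla f|^2\, ,
\end{align}
and the theorem follows. \qed

\section{Proof of Theorem \ref{t:hessian}}\label{s:hessian}

We continue to work on a normalized ball. Let $\phi$ be a cutoff function supported in $B_3$, with $\phi=1$ on $B_2$ and $|\nabla\phi|\le2$. Theorem \ref{t:hardy} with $f=\phi v$, followed by Theorem \ref{t:root}, gives
\begin{align}\label{e:weighted}
\int_{B_2}r_A^{-2}|F|\le\int r_A^{-2}(\phi v)^2\le C\Lambda_0\int_{B_3}\big(v^2+|\nabla v|^2\big)\le C\Lambda_0^2\, .
\end{align}
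It remains to bound the hessian by the left side. This is a linear estimate. We include the proof to show that no derivative of the Riemann tensor is involved.

\begin{lemma}\label{l:local}
If $x\in B_2$ and $r=r_A(x)$, then $\int_{B_{r/8}(x)}|\nabla^2F|\le Cr^{-2}\int_{B_{r/2}(x)}|F|$.
\end{lemma}

\begin{proof}
Rescale so that $r=1$, which does not increase the curvature of $g$, and center all balls at $x$. On $B_1$ we have $|F|\le1$, so $|\Delta F|\le C|F|$ by \eqref{e:weitzenbock}, and $\Delta|F|\ge-C|F|$ weakly. The Caccioppoli inequality and Moser's mean value inequality give
\begin{align}\label{e:moser}
\int_{B_{1/6}}\big(|F|^2+|\nabla F|^2\big)\le C\sup_{B_{1/4}}|F|^2\le C\Big(\int_{B_{1/2}}|F|\Big)^2\, .
\end{align}
Now view $F$ as a section of $V=\bigwedge^2T^*M\otimes\operatorname{ad}P$, whose curvature $R^V$ is bounded by $C$ on $B_1$. Let $\psi$ be a smooth cutoff function supported in $B_{1/6}$, with $\psi=1$ on $B_{1/8}$ and $|\nabla\psi|\le C$. The $V$-valued one form $\alpha=\psi\nabla F$ satisfies
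\begin{align}
d_\nabla\alpha=d\psi\wedge\nabla F+\psi R^VF\, ,\qquad d_\nabla^*\alpha=-\nabla_{\nabla\psi}F-\psi\Delta F\, .
\end{align}
The integrated Weitzenb\"ock formula for one forms therefore gives
\begin{align}
\int_{B_{1/8}}|\nabla^2F|^2\le\int|\nabla\alpha|^2&\le\int\big(|d_\nabla\alpha|^2+|d_\nabla^*\alpha|^2+C|\alpha|^2\big)\notag\\
&\le C\int_{B_{1/6}}\big(|F|^2+|\nabla F|^2\big)\, .
\end{align}
The lemma follows from \eqref{e:moser} and Cauchy--Schwarz.
\end{proof}

We multiply the estimate of Lemma \ref{l:local} by $r_A(x)^{-n}$, integrate over $x\in B_{5/4}$, and exchange the order of integration. Because $r_A$ is $1$-Lipschitz,
\begin{align}
d(x,y)<\tfrac19r_A(y)\ &\Longrightarrow\ d(x,y)<\tfrac18r_A(x)\, ,\notag\\
d(x,y)<\tfrac12r_A(x)\ &\Longrightarrow\ \tfrac23r_A(y)\le r_A(x)\le2r_A(y)\, .
\end{align}
Thus each $y\in B_1$ receives weight at least $c$ on the left. On the right only points $y\in B_2$ occur, and each receives weight at most $Cr_A(y)^{-2}$. With \eqref{e:weighted} we conclude that
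\begin{align}\label{e:normalized_hessian}
\int_{B_1}|\nabla^2F|\le C\int_{B_2}r_A^{-2}|F|\le C\Big(1+\int_{B_{10}}|F|^2\Big)^2\, .
\end{align}

Finally, assume only \eqref{e:assumptions}. Volume comparison and the injectivity radius estimate of \cite{CGT} give $\Vol(B_2)\le C(n,K)$ and $\inj\ge c(n,K)$ on $B_{3/2}$. Hence there is $s=s(n,K)\le 1/20$ such that, for every $q\in B_1$, the ball $B_{10s}(q)$ is normalized in the metric $s^{-2}g$. The rescaled energy of each such ball is at most $C(n,K)\Lambda$. We cover $B_1$ by at most $C(n,K)$ balls $B_s(q)$, apply \eqref{e:normalized_hessian} to each, and sum. Since $\Vol(B_1)\ge c(n,K)$, this proves Theorem \ref{t:hessian}. \qed

\begin{remark}
The theorems are proved here, as in \cite{NV}, for smooth connections. We only indicate the changes needed for the singular stationary connections of \cite{TT}. These are smooth off a closed set $\Sigma$ with $\cH^{n-4}(\Sigma)=0$, and still satisfy monotonicity and $\epsilon$-regularity. There are cutoff functions $\psi_j$ vanishing near $\Sigma$, with $\psi_j\to1$ a.e.\ and $\nabla\psi_j\to0$ in $L^4_{loc}$. Since $v\in L^4$, replacing $\phi$ by $\phi\psi_j$ in Section \ref{s:root} and in \eqref{e:weighted} costs only $\int\phi^2v^2|\nabla\psi_j|^2\to0$. In Theorem \ref{t:slices} one also takes $z_i$ outside the projection of the singular set of $A_i$ to $\cL$, which is a null set.
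\end{remark}

\end{document}
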